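\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,float}
\usepackage[left=1.125in,right=1.125in,top=1in,bottom=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

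\title{Capacity-Achieving List-Decodable Codes from Sublinear Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many random bits it takes to generate an efficiently encodable code that approaches list-decoding capacity over a fixed alphabet, such as the binary one. For lists of size $L$, the best previous constructions use $\Theta(Ln)$ bits. Mosheiff, Resch, Shang and Yuan (2024) identified linear randomness as a barrier for the existing techniques.

We break this barrier. For every radius $\rho$ and every $\eps>0$, we use $O(n^{1-\eps/4}\log n)$ random bits to sample, in polynomial time, a code of rate $1-h(\rho)-\eps$ that is list-decodable from radius $\rho$ with lists of size $O(\eps^{-3}\log(2/\eps))$. Such a code can also be constructed deterministically in time $2^{o(n)}$. It is a subcode of a fully explicit code whose lists have size $2^{o(n)}$. A different subcode achieves the Elias bound, with rate $1-h(\rho)-1/L-\eps$, using $2n+o(n)$ random bits regardless of $L$.

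The explicit code is a Reed--Solomon code over a prime field with its symbols written in binary; in particular, these codes are not linear. We analyze it with a sharp soft-decision form of the recent hidden-derivative method, and show that all of its lists obey one common differential equation. For linear codes we give a smaller improvement: an optimal-size ensemble in which both the code and its dual share the local properties of random linear codes.
\end{abstract}

\section{Introduction}\label{sec:intro}

A code $\cC\subseteq\Sigma^n$ over an alphabet of $q$ symbols has \emph{rate} $R=\frac1n\log_q|\cC|$. It is \emph{$(\rho,L)$-list-decodable} if every Hamming ball of radius $\rho n$ contains fewer than $L$ codewords. For $0<\rho<1-1/q$, any fixed rate above the \emph{capacity} $1-h_q(\rho)$ forces exponentially large lists. On the other hand, random codes are $(\rho,L)$-list-decodable at rate $1-h_q(\rho)-O(1/L)$ \cite{Eli91}. Following Mosheiff, Resch, Shang and Yuan \cite{MRSY24}, we call the latter tradeoff the \emph{Elias bound}.

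Over large alphabets, explicit codes approaching capacity have been known since the work of Guruswami and Rudra \cite{GR08}. Explicit codes can now match random linear codes on a broad class of properties \cite{JS25,GGH26}, and Reed--Solomon codes over prime fields were recently decoded up to capacity \cite{BCPZZ26,Jer26,HKS26}. In all of these results the alphabet must grow as the gap to capacity shrinks. Over a fixed alphabet the problem is a major open one \cite{KR26}. Explicit binary codes reach the Blokh--Zyablov bound \cite{GR09}, and come polynomially close to the optimal rate when $\rho$ is near $1/2$ \cite{TS17}.

\medskip
A natural measure of progress is therefore the number of random bits that a polynomial-time construction needs. Random linear codes achieve the Elias bound \cite{GHK11,LW18} with $O(n^2)$ bits. For constant $L$, low-density parity-check codes need $O(n\log n)$ bits \cite{MRRSW20}, and puncturings of low-bias codes need $O(Ln)$ bits \cite{GM22,PP23}. The algebraic ensembles of \cite{MRSY24} need $Ln$ bits in the binary case, or $L(1-R)n$ bits when $1/R$ is an integer.

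Each of these ensembles is analyzed through \emph{local similarity} to a random linear code: any $L$ linearly independent vectors are shown to lie in the code with probability at most about $q^{-L(1-R)n}$. Events this rare cannot be produced with $o(n)$ random bits. The authors of \cite{MRSY24} point out this obstacle and pose the challenge of constructing codes with the parameters of random codes from sublinear randomness. To our knowledge, no polynomial-time construction with $o(n)$ random bits was known to approach capacity over a fixed alphabet, even with lists of size $2^{o(n)}$.

\subsection{Our Results}\label{sec:results}

Fix any alphabet size $q\ge2$, any radius $0<\rho<1-1/q$, and any gap $0<\eps<1-h_q(\rho)$. The following statements hold for every sufficiently large $n$. Our main result reaches capacity with constant list size and sublinear randomness.

\begin{theorem}[Follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:det}]\label{thm:intro-main}
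There is a polynomial-time procedure that consumes $O(n^{1-\eps/4}\log n)$ random bits and outputs a polynomial-time encoder for a code $\cC\subseteq\Sigma^n$ such that:
\begin{itemize}
\item $\cC$ has rate at least $1-h_q(\rho)-\eps$; and
\item with probability at least $1-2^{-n^{1-\eps/4}}$, $\cC$ is $(\rho,L)$-list-decodable with $L=O(\eps^{-3}\log(2/\eps))$.
\end{itemize}
Moreover, a good seed can be found, and the code can be list-decoded, deterministically in time $2^{O(n^{1-\eps/4}\log n)}$.
\end{theorem}

These codes are subcodes of a code that uses no randomness at all. Choose a prime $p\approx n$, evaluate a polynomial over $\F_p$ at about $n/\log_qn$ points, and write the values in base $q$.

\begin{theorem}[Follows from Theorem~\ref{thm:explicit}]\label{thm:intro-explicit}
This explicit code has rate at least $1-h_q(\rho)-\eps$ and is $(\rho,L)$-list-decodable with $L=2^{O(n^{1-\eps/4}\log n)}$.
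\end{theorem}

A second subcode attains the Elias bound itself. Here the factor $L$ disappears from the randomness of all previous constructions.

\begin{theorem}[Follows from Theorem~\ref{thm:elias}]\label{thm:intro-elias}
For every constant $L$, one can sample in polynomial time, using $(2+o(1))n\log_2q$ random bits, a polynomial-time encodable code of rate at least $1-h_q(\rho)-1/L-\eps$ that is $(\rho,L)$-list-decodable with high probability.
\end{theorem}

\paragraph{Limitations.} The ideal statement would combine the randomness of Theorem~\ref{thm:intro-main} with the list size of Theorem~\ref{thm:intro-elias}, and would produce linear codes. We do not prove it. With sublinear randomness our list size is roughly $\eps^{-3}$ rather than $\eps^{-1}$. The three codes above are nonlinear, and we obtain no result on their minimum distance, so the Gilbert--Varshamov (GV) version of the question in \cite{MRSY24} remains open.

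\paragraph{Linear codes.} The main theorem of \cite{MRSY24} concerns linear codes that are $\ell$-locally similar to random linear codes together with their duals, and it uses $2\ell n\log_2q$ bits. In Section~\ref{sec:linear} we reduce this to $\ell\max\{R,1-R\}\,n\log_2q$ bits, which is optimal for the condition that their proof verifies. Figure~\ref{fig:table} compares the results.

\begin{figure}[H]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
Source & Linear & List size $L$ & Random bits\\
\hline
\cite{GHK11,LW18} & yes & $O(1/\eps)$ & $O(n^2)$\\
\cite{MRRSW20} & yes & $O(1/\eps)$ & $O(Ln\log n)$\\
\cite{GM22,PP23} & yes & $O(1/\eps)$ & $O(Ln)$\\
\cite{MRSY24} & yes & $O(1/\eps)$ & $Ln$; with the dual, $2Ln$\\
\hline
Proposition~\ref{prop:linear} & yes & $O(1/\eps)$ & with the dual, $L\max\{R,1-R\}n$\\
Theorem~\ref{thm:intro-elias} & no & $O(1/\eps)$ & $2n+o(n)$\\
Theorem~\ref{thm:intro-main} & no & $O(\eps^{-3}\log(2/\eps))$ & $O(n^{1-\eps/4}\log n)$\\
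Theorem~\ref{thm:intro-explicit} & no & $2^{O(n^{1-\eps/4}\log n)}$ & $0$\\
\hline
\end{tabular}
\caption{Binary codes of rate $R=1-h_2(\rho)-\eps$ with polynomial-time sampling and encoding. ``With the dual'' means that the dual code also achieves the Elias bound.}
\label{fig:table}
\end{figure}

\subsection{Techniques}\label{sec:techniques}

Our starting point is the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26}, developed further in \cite{Jer26,HKS26}. It interpolates a differential equation of order $d$ that is satisfied by every polynomial close to the received word. A theorem of Kopparty \cite{Kop15} then bounds the number of solutions by $p^{O(d)}$. We take from \cite{BCPZZ26} the backward Taylor substitution and the idea of grading monomials by the order of their derivatives.

Those works keep $d$ constant, and handle list-recovery from input lists of bounded size \cite{Jer26}. A binary Hamming ball, however, allows about $p^{h_2(\rho)}$ values for each symbol of $\F_p$. We show that an equation of order $d$ can accommodate $d^{1-R-o(1)}$ values per symbol at rate $R$, and this exponent is optimal. Below capacity we have $h_2(\rho)<1-R$, so an order $d=n^{1-\Omega(\eps)}$ suffices. To handle unevenly distributed errors we use soft information, as Koetter and Vardy do \cite{KV03}, but with multiplicities that depend on \emph{log}-likelihoods. This gives Theorem~\ref{thm:intro-explicit}. Theorem~\ref{thm:intro-elias} follows by passing to a pseudorandom subcode.

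\medskip
That last step takes a union bound over the $q^n$ received words, which inherently costs $\Omega(n)$ random bits. To avoid it, we interpolate in $t=O(1/\eps)$ unknown polynomials at once. The received word then accounts for only a $1/t$ fraction of the entropy, and we can average over it. The result is a \emph{single} equation that is satisfied by any $t$ codewords lying in a common ball.

A differential equation constrains the short Taylor expansions of its solutions. We prove that, among the expansions of the members of a list at a given point, all but $t-1$ are nearly determined by the others. This holds even where the equation is singular. Consequently only $2^{o(n)}$ patterns of expansions occur, over all received words together, and we can afford a union bound over these patterns.

We use the union bound to choose a linear hash of the expansions, built from linearized polynomials as in \cite{MRSY24}. Together with the subspace designs of Guruswami and Kopparty \cite{GK16}, the hash confines every list to a subspace of dimension $O(\eps^{-2})$. Finally, we restrict the messages to a subspace-evasive set. This set is obtained by composing a small evasive graph with a subspace design, a composition that appears in recent work of Brakensiek et al.\ \cite{BCC26}. We include a proof of the version that we need.

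\section{Preliminaries}\label{sec:prelims}

\subsection{Miscellaneous Notation}

We write $[n]=\{1,\dots,n\}$, $\Sigma=\{0,\dots,q-1\}$ and
\[
h_q(x)=x\log_q\frac{q-1}{x}+(1-x)\log_q\frac1{1-x}.
\]
The parameters $q,\rho,\eps$ are fixed (and rational, when running times are discussed), and $n$ is sufficiently large in terms of them. Asymptotic notation may hide a dependence on these parameters, except that the constant in $O(\eps^{-3}\log(2/\eps))$ is absolute. For a polynomial $w$ in $T$, $\ord w$ is its order of vanishing at $T=0$, with $\ord 0=\infty$.

\subsection{Algebraic Concepts}

The \emph{Hasse derivatives} of $f\in\F[X]$ are defined by $f(X+T)=\sum_jf^{[j]}(X)T^j$. A \emph{differential polynomial of order $d$ in $t$ functions} is a polynomial $Q$ in $X$ and the variables $Y_{a,j}$, where $a\in[t]$ and $0\le j\le d$. Its \emph{$Y$-degree} is its total degree in the $Y_{a,j}$. For $\bm f=(f_1,\dots,f_t)$, we write $Q[\bm f]\in\F[X]$ for the result of substituting $f_a^{[j]}$ for $Y_{a,j}$.

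\begin{proposition}[{\cite[Theorem 4.3]{Kop15}, as restated in \cite{BCPZZ26}}]\label{prop:kop}
Let $p\ge k>d$ with $p$ prime. Let $Q\in\F_p[X,Y_0,\dots,Y_d]$ be nonzero, with degree less than $p$ in each $Y_j$ and $(1,k-1,\dots,k-d-1)$-weighted degree less than $p^2$. Then at most $p^{4d+6}$ polynomials $f$ of degree less than $k$ satisfy $Q[f]=0$, and they can be found in time $p^{O(d+1)}$.
\end{proposition}

We use B\'ezout's inequality in the following form, valid over every field (see \cite[Section 12.3]{Ful98}): a system of $j$ equations of degree at most $D$ in $j$ unknowns has at most $D^j$ solutions at which its Jacobian is nonsingular. An extension of $\F_p$ of degree $B$ can be constructed deterministically in time $\poly(p,B)$ \cite{Sho90}.

The next lemma is the discrete Brascamp--Lieb inequality \cite{CDKSY13}, which was brought to list-recovery in \cite{BCDZ25}. We give a proof by the well-known doubling argument (cf.\ \cite{GN14}).

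\begin{lemma}\label{lem:BL}
Let $p$ be prime, let $\pi_1,\dots,\pi_J$ be linear maps on a finite $\F_p$-vector space $V$, and let $c>0$. Suppose that $\sum_u\dim\pi_u(V')\ge c\dim V'$ for every subspace $V'\le V$. Then $\prod_u|\pi_u(S)|\ge|S|^c$ for every $S\subseteq V$.
\end{lemma}

\begin{proof}
For a $V$-valued random variable $X$, put $\Phi(X)=cH(X)-\sum_uH(\pi_uX)$, where $H$ is Shannon entropy. It suffices to show $\Phi\le0$ and to apply this to the uniform distribution on $S$.

By compactness, we can choose $X$ of largest entropy among the maximizers of $\Phi$. Let $X'$ be an independent copy, and let $Y=X+X'$. Then $2H(X)=H(Y)+H(X\mid Y)$, and
\[
2H(\pi_uX)=H(\pi_uY)+H(\pi_uX\mid\pi_uY)\ge H(\pi_uY)+H(\pi_uX\mid Y).
\]
Hence $2\Phi(X)\le\Phi(Y)+\mathbb E_y\Phi(X\mid Y=y)$, so $Y$ is also a maximizer. Thus $H(Y)\le H(X)=H(Y\mid X')$, which means that $Y$ is independent of $X'$. The law of $X$ is therefore invariant under translation by differences of points in its support. So $X$ is uniform on a coset of a subgroup $V'$. Since $p$ is prime, $V'$ is a subspace, and the hypothesis gives $\Phi(X)\le0$.
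\end{proof}

\subsection{Bounded Independence}\label{sec:indep}

We need three standard families of hash functions.
\begin{enumerate}
\item[(H1)] If the coefficients of $\sum_{i<s}\eta_iX^{q^i}$ are uniform in $\F_{q^m}$, then this $\F_q$-linear map sends any $s$ or fewer $\F_q$-linearly independent elements to independent uniform ones. This holds because the Moore matrix has full rank; see \cite[Lemma 3.1]{MRSY24}.
\item[(H2)] A uniform polynomial of degree less than $\ell$ over a finite field sends any $\ell$ distinct elements to independent uniform ones.
\item[(H3)] There is a family of functions $g:\{0,1\}^K\to\{0,1\}^m$, computable in time $\poly(K,m,L)$ from a seed of $2mL+O(\log(KmL))$ bits, such that $g$ takes any prescribed values on any $L$ distinct inputs with probability at most $2^{1-mL}$. These are the $2^{-mL}$-almost $mL$-wise independent bit strings of \cite{NN93,AGHP92}.
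\end{enumerate}
In place of a uniform seed from a finite set $\Omega$, we may use a uniform seed among the first $2^{\lfloor\log_2|\Omega|\rfloor}$ elements of $\Omega$. This at most doubles the probability of failure.

\section{Explicit Codes from Hidden Derivatives}\label{sec:explicit}

We begin by defining the explicit code. Put $h=h_q(\rho)$, let $0<\eps<1-h$, and set
\[
r=\lceil\log_qn\rceil,\qquad N=\lfloor n/r\rfloor,\qquad k=\lceil(1-h-\eps/2)N\rceil,\qquad d=\lceil n^{1-\eps/4}\rceil .
\]
Let $p$ be the largest prime that is at most $q^r$, so that $n/2\le p<qn$. Note that $d=o(k)$ and $N=o(p)$, and that $N\log_qp$ and $N\log_qn$ both equal $(1+o(1))n$.

Let $\cP_k$ be the space of polynomials over $\F_p$ of degree less than $k$. For $f\in\cP_k$, define $\Enc(f)\in\Sigma^n$ by writing each of $f(1),\dots,f(N)$ with $r$ digits in base $q$ and padding with zeros. This map is injective. The \emph{list} of a word $\bm z\in\Sigma^n$ is
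\[
\cL(\bm z)=\{f\in\cP_k:\ \Enc(f)\text{ differs from }\bm z\text{ in at most }\rho n\text{ positions}\}.
\]

The analysis rests on the following interpolation lemma, which holds for all values of its parameters.

\begin{lemma}\label{lem:interp}
Let $\alpha_1,\dots,\alpha_N$ be distinct elements of a finite field $\F$. Let $k\le N$ and $t,d\ge1$, and put $\lambda=2+\ln d$. For $i\in[N]$, let $\mu_i:\F^t\to[0,1]$ satisfy $\sum_y\mu_i(y)\le1$. Then there is a nonzero differential polynomial $Q$ of order $d$ in $t$ functions, with $X$-degree at most $Nd$ and $Y$-degree at most $2d$, such that $Q[\bm f]=0$ for every $t$-tuple $\bm f$ of polynomials of degree less than $k$ satisfying
\begin{equation}\label{eq:likely}
\prod_{i=1}^N\mu_i(\bm f(\alpha_i))\ \ge\ \Big(d^{\,k-N}\,(e^7t\lambda^3)^N\Big)^t .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Counting monomials.} Call a monomial \emph{hidden} if it involves only the variables $Y_{a,j}$ with $j\ge1$. Give $Y_{a,j}$ weight $j$. Let $P(W)$ be the number of hidden monomials of weight at most $W$, and let $P^*(W)$ be the number of these that have degree at most $d$.

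Put $\beta=t\lambda/d$ and $x=e^{-\beta}$. Draw a hidden monomial $M$ with probability $x^{\wt(M)}/\cZ$, where $\cZ=\prod_{j=1}^d(1-x^j)^{-t}$. Its exponents are independent geometric variables, so
\[
\mathbb E\deg M=t\sum_{j=1}^d\frac1{e^{\beta j}-1}\le\frac t\beta(1+\ln d)=d\Big(1-\frac1\lambda\Big).
\]
By Markov's inequality, $\deg M\le d$ with probability at least $1/\lambda$. Therefore, for every integer $m\ge0$,
\begin{equation}\label{eq:gf}
\sum_{W\ge0}P^*(W)x^W\ge\frac1\lambda\cdot\frac{\cZ}{1-x},\qquad\qquad
\sum_{W\ge0}P(W+m)x^W\le x^{-m}\cdot\frac{\cZ}{1-x}.
\end{equation}

\emph{The unknowns.} Let $\cQ_W$ be the span of the monomials $X^i\,Y_{1,0}^{b_1}\cdots Y_{t,0}^{b_t}\,M$ with $0\le i<Nd/\lambda$, with $0\le b_a<d/(t\lambda)$, and with $M$ hidden, of degree at most $d$ and weight at most $W$. Its elements obey the degree bounds of the lemma. Writing $G=(d/(t\lambda))^t/(2\lambda^2)$, we have
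\begin{equation}\label{eq:dim}
\dim\cQ_W\ge2NdG\lambda\,P^*(W).
\end{equation}
If $Q\in\cQ_W$ and every $f_a$ has degree less than $k$, then
\begin{equation}\label{eq:deg}
\deg Q[\bm f]<Nd/\lambda+k(d+d/\lambda)\le kd+2Nd/\lambda .
\end{equation}

\emph{The constraints.} For $i\in[N]$ and $y\in\F^t$, let
\[
m_{i,y}=\max\{0,\lfloor\beta^{-1}\ln(G\mu_i(y))\rfloor\}.
\]
Since $G\le d^t$, we have $m_{i,y}\le d$. If $m_{i,y}>0$, then $x^{-m_{i,y}}\le G\mu_i(y)$. We require that $Q$ become divisible by $T^{m_{i,y}}$ under the substitution
\begin{equation}\label{eq:subst}
X=\alpha_i+T,\qquad Y_{a,0}=y_a-\sum_{j=1}^d(-T)^jY_{a,j}\quad(a\in[t]).
\end{equation}
In \eqref{eq:subst}, every unit of weight comes with a factor of $T$. So for $Q\in\cQ_W$, the coefficient of $T^u$ in the result is a combination of hidden monomials of weight at most $W+u$. Our requirements therefore amount to at most
\[
K(W)=\sum_{i,y}m_{i,y}\,P(W+m_{i,y})
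\]
homogeneous linear equations. By \eqref{eq:gf} and \eqref{eq:dim},
\[
\sum_{W\ge0}K(W)x^W\le NdG\,\frac{\cZ}{1-x}<2NdG\,\frac{\cZ}{1-x}\le\sum_{W\ge0}(\dim\cQ_W)\,x^W .
\]
Hence $K(W)<\dim\cQ_W$ for some $W$, and a nonzero solution $Q\in\cQ_W$ exists.

\emph{Vanishing.} Let $\bm f$ satisfy \eqref{eq:likely}, and put $m_i=m_{i,\bm f(\alpha_i)}$. Expanding $f_a$ around $\alpha_i+T$ gives $f_a(\alpha_i)=\sum_{j\ge0}(-T)^jf_a^{[j]}(\alpha_i+T)$. Thus the polynomials $Y_{a,j}=f_a^{[j]}(\alpha_i+T)$ satisfy \eqref{eq:subst} modulo $T^{d+1}$, with $y=\bm f(\alpha_i)$. It follows that $Q[\bm f]$ vanishes to order at least $m_i$ at $\alpha_i$. Using \eqref{eq:likely} and $\beta\le2t$, we get
\begin{align*}
\beta\sum_im_i&\ge N\ln G+\sum_i\ln\mu_i(\bm f(\alpha_i))-\beta N\\
&\ge tk\ln d+tN(7+2\ln\lambda)-N\ln(2\lambda^2)-2tN\\
&\ge tk\ln d+4.3\,tN .
\end{align*}
On the other hand, $\beta(kd+2Nd/\lambda)=tk\ln d+2tk+2tN\le tk\ln d+4tN$. By \eqref{eq:deg}, $Q[\bm f]$ has more zeros than its degree, so $Q[\bm f]=0$.
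\end{proof}

\begin{remark}\label{rem:sharp}
Take $t=1$ and let each $\mu_i$ be uniform on a set of size $\ell$. Then \eqref{eq:likely} asks that $\ell\le d^{1-k/N}/(e^7\lambda^3)$. The exponent $1-k/N$ cannot be increased by a constant. Indeed, for $N=p$, random sets of size $\ell$ capture $\ell^Np^{k-N}$ polynomials on average, while Proposition~\ref{prop:kop} allows only $p^{4d+6}$.
\end{remark}

We now apply the lemma to Hamming balls. From here on, $t=\lceil4/\eps\rceil$.

\begin{lemma}\label{lem:equations}
There are nonzero differential polynomials of order $d$ over $\F_p$, with $X$-degree at most $Nd$ and $Y$-degree at most $2d$, as follows.
\begin{enumerate}
\item For each $\bm z\in\Sigma^n$, a polynomial $Q_{\bm z}$ in one function such that $Q_{\bm z}[f]=0$ for all $f\in\cL(\bm z)$.
\item A single polynomial $Q$ in $t$ functions such that $Q[\bm f]=0$ for all $\bm z\in\Sigma^n$ and all $\bm f\in\cL(\bm z)^t$.
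\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\F_p$ and $\zeta\in\Sigma^r$, put $\pi(y\mid\zeta)=(\frac{\rho}{q-1})^j(1-\rho)^{r-j}$, where $j$ is the number of digits of $y$ that differ from $\zeta$. Then $\sum_y\pi(y\mid\zeta)\le1$. Let $\zeta_1,\dots,\zeta_N$ be the first $N$ blocks of $r$ symbols of $\bm z$. Since $\frac\rho{q-1}<1-\rho$ and $rN\le n$, every $f\in\cL(\bm z)$ satisfies
\[
\prod_{i=1}^N\pi(f(i)\mid\zeta_i)\ge\Big(\frac\rho{q-1}\Big)^{\rho n}(1-\rho)^{(1-\rho)n}=q^{-hn}.
\]
For the first item, take $\mu_i=\pi(\cdot\mid\zeta_i)$. For the second, take
\[
\mu_i(y_1,\dots,y_t)=q^{-r}\sum_{\zeta\in\Sigma^r}\ \prod_{a=1}^t\pi(y_a\mid\zeta),
\]
which does not depend on $\bm z$. Keeping only the term $\zeta=\zeta_i$ shows that $\prod_i\mu_i(\bm f(i))\ge q^{-n-thn}$ for $\bm f\in\cL(\bm z)^t$.

In both cases, \eqref{eq:likely} follows from
\[
q^{-(h+1/t)n}\ge d^{\,k-N}(e^7t\lambda^3)^N .
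\]
As $N\ln\lambda=o(n)$, the right side equals $q^{-(h+\eps/2)(1-\eps/4)n+o(n)}$. Since $h+\eps/2<1$, we have $(h+\eps/2)(1-\eps/4)>h+\eps/4\ge h+1/t$. So the inequality holds for large $n$.
\end{proof}

\begin{theorem}\label{thm:explicit}
The code $\Enc(\cP_k)$ has rate $1-h-\eps/2+o(1)$ and is encodable in deterministic polynomial time. Every list $\cL(\bm z)$ has at most $\Delta:=p^{4d+6}$ elements.
\end{theorem}

\begin{proof}
The rate is $(k\log_qp)/n$. For the list size, apply Proposition~\ref{prop:kop} to $Q_{\bm z}$. Its $Y$-degree is at most $2d<p$, and its weighted degree is at most $3Nd<p^2$.
\end{proof}

Once the lists are subexponential, a union bound over received words gives the Elias bound.

\begin{theorem}\label{thm:elias}
Let $L$ be a constant with $1/L+\eps<1-h$. Using $(2+o(1))n\log_2q$ random bits, one can sample in polynomial time a polynomial-time encodable code of rate at least $1-h-1/L-\eps$. It is $(\rho,L)$-list-decodable with probability at least $1-2^{1-d}$.
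\end{theorem}

\begin{proof}
Let $K=\lfloor k\log_2p\rfloor$, and embed $\{0,1\}^K$ in $\cP_k$ by a change of base. Let
\[
m=\Big\lceil\frac{n\log_2q+d}{L}+\log_2\Delta\Big\rceil=\Big(\frac1L+o(1)\Big)n\log_2q .
\]
Sample $g:\{0,1\}^{K-m}\to\{0,1\}^m$ from (H3), and encode a message $x$ as $\Enc(x,g(x))$. The claims on the rate and the seed length follow.

Any $L$ distinct elements of $\{0,1\}^K$ all lie on the graph of $g$ with probability at most $2^{1-mL}$. At most $q^n\Delta^L$ sets of $L$ elements are contained in a list. So the probability of failure is at most $q^n\Delta^L2^{1-mL}\le2^{1-d}$.
\end{proof}

\section{Pseudorandom Subcodes from Local Expansions}\label{sec:subcodes}

We keep the notation of Section~\ref{sec:explicit}, including the polynomial $Q$ from the second item of Lemma~\ref{lem:equations}. Set
\[
\kappa=\lceil64/\eps\rceil,\qquad b=\kappa d,\qquad B=\kappa b,\qquad s=\kappa t .
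\]
Thus $\kappa$ and $s$ are constants, while $b$ and $B$ are $\Theta(d)$.

Let $\K=\F_p(\xi)$ be an extension of degree $\kappa$, and put $\xi_u=\xi+u$ for $u\in[p]$. Each $\xi_u$ has $\kappa$ conjugates over $\F_p$. No two of the $\xi_u$ are conjugate, because their traces differ.

\begin{definition}[Views]
The \emph{view} of $f\in\cP_k$ at $u$ is $v_u(f)=f(\xi_u+T)\bmod T^b$. It lies in the space $\K[T]_{<b}$ of polynomials of degree less than $b$, which we identify with $\F_p^B$. The map $v_u$ is $\F_p$-linear.
\end{definition}

The following is the subspace design theorem of Guruswami and Kopparty \cite{GK16}, with their proof.

\begin{lemma}\label{lem:design}
If $V\le\cP_k$ has dimension $w\le b/2$, then $\sum_{u\in[p]}\dim(V\cap\ker v_u)\le2wk/B$.
\end{lemma}

\begin{proof}
Consider the Wronskian $\det(f_i^{[j]})_{i\in[w],\,0\le j<w}$ of a basis of $V$. It has degree at most $wk$, and a change of basis multiplies it by a nonzero constant. It is nonzero: for a monic basis with distinct degrees $d_i<p$, its leading coefficient is $\det\binom{d_i}{j}$, a nonzero multiple of a Vandermonde determinant.

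Let $c_u=\dim(V\cap\ker v_u)$, and choose a basis with $c_u$ elements in $\ker v_u$. The corresponding rows vanish to order at least $b-w+1\ge b/2$ at $\xi_u$. So the Wronskian vanishes to order at least $c_ub/2$ at each of the $\kappa$ conjugates of $\xi_u$. Hence $\sum_uc_uB/2\le wk$.
\end{proof}

\subsection{Lists Have Few Local Patterns}

We now show that in any solution of $Q[\bm f]=0$, one view is nearly determined by the others. Which view it is may depend on the solution. This freedom lets us handle singular points, as in Oesterl\'e's count of the reductions of $p$-adic points on a variety \cite{Oes82}.

Fix $u$ and put $D=2d$. For $w\in\K[T]$, let $\theta_jw=T^jw^{[j]}$, so that $\theta_jT^i=\binom ijT^i$. For $\bm w\in\K[T]^t$, write $\theta\bm w=(\theta_jw_a)_{a\in[t],\,0\le j\le d}$. Define
\[
F(Z)=T^{dD}\,Q\big(\xi_u+T,\ (T^{-j}Z_{a,j})_{a,j}\big)\ \in\ \K[T][Z].
\]
This is a nonzero polynomial of $Z$-degree at most $D$ and $T$-degree at most $Nd+dD$. If $Q[\bm f]=0$, then $F(\theta\tilde{\bm f})=0$, where $\tilde f_a=f_a(\xi_u+T)$.

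For exponent vectors $\nu$, define $F_\nu$ by $F(Z+Z')=\sum_\nu F_\nu(Z)Z'^\nu$. Let $\partial_{a,j}$ denote the partial derivative in $Z_{a,j}$, and let $\bm e_{a,j}$ be the corresponding unit vector. Then
\begin{equation}\label{eq:partial}
\partial_{a,j}F_\nu=(\nu_{a,j}+1)\,F_{\nu+\bm e_{a,j}} .
\end{equation}

\begin{definition}[Pinned entries]
Let $\bm w\in(\K[T]_{<b})^t$. The entry $w_a$ is \emph{pinned} by the other entries if there are an exponent vector $\nu$ with $|\nu|<D$ and an integer $\sigma$ such that
\begin{equation}\label{eq:pinned}
\min_{0\le j\le d}\ \ord\,(\partial_{a,j}F_\nu)(\theta\bm w)=\sigma
\qquad\text{and}\qquad
\ord F_\nu(\theta\bm w)\ge\sigma+b .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:pinned}
The following hold.
\begin{enumerate}
\item If $Q[\bm f]=0$, then some entry of $(v_u(f_1),\dots,v_u(f_t))$ is pinned by the others.
\item For each $a$ and each choice of $(w_{a'})_{a'\ne a}$, at most $p^{3b}$ values of $w_a$ are pinned.
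\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, let $\bm w$ be the tuple of views. The operators $\theta_j$ preserve divisibility by $T^b$. So $\theta\tilde{\bm f}=\theta\bm w+T^bZ'$ for some $Z'$ with entries in $\K[T]$, and
\[
0=\sum_\nu F_\nu(\theta\bm w)\,T^{b|\nu|}\,Z'^\nu .
\]
Put $\omega(\nu)=\ord F_\nu(\theta\bm w)+b|\nu|$. Since $F\ne0$, the minimum of $\omega$ is finite. If it were attained only at $\nu=0$, the sum above would be nonzero. So it is attained at some vector $\nu+\bm e_{a,j}$, necessarily with $|\nu|<D$.

Let $\sigma=\ord F_{\nu+\bm e_{a,j}}(\theta\bm w)$. Minimality gives $\ord F_{\nu+\bm e_{a,j'}}(\theta\bm w)\ge\sigma$ for all $j'$, and also $\ord F_\nu(\theta\bm w)\ge\sigma+b$. As $\nu_{a,j}+1\le D<p$, identity \eqref{eq:partial} now yields \eqref{eq:pinned}.

\medskip
For the second item, first fix $\nu$ and $\sigma$ as well. Write $w_a=\sum_{i<b}c_iT^i$. For $0\le l<b$, let $E_l(c_0,\dots,c_{b-1})$ be the coefficient of $T^{\sigma+l}$ in $F_\nu(\theta\bm w)$. This is a polynomial over $\K$ of degree at most $D$.

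Consider a point $\bm c$ satisfying \eqref{eq:pinned}. Every $E_l$ vanishes at $\bm c$. Let $\gamma_j$ be the coefficient of $T^\sigma$ in $(\partial_{a,j}F_\nu)(\theta\bm w)$ at this point; the $\gamma_j$ are not all zero. By the chain rule,
\[
\frac{\partial}{\partial c_i}F_\nu(\theta\bm w)=\sum_{j=0}^d(\partial_{a,j}F_\nu)(\theta\bm w)\binom ijT^i\equiv\chi(i)\,T^{\sigma+i}\pmod{T^{\sigma+i+1}},
\]
where $\chi(i)=\sum_{j=0}^d\gamma_j\binom ij$. Thus the Jacobian $(\partial E_l/\partial c_i)$ at $\bm c$ is triangular, with diagonal $\chi(0),\dots,\chi(b-1)$.

Since $d<b<p$, the function $\chi$ is a nonzero polynomial of degree at most $d$, evaluated at distinct points of $\K$. So the zeros on the diagonal are contained in some index set $I$ of size $d$. Once $I$ and $(c_i)_{i\in I}$ are fixed, the remaining coordinates of $\bm c$ form a nonsingular solution of the square system $E_l=0$, $l\notin I$. By B\'ezout's inequality, there are at most $D^b\le p^b$ such solutions.

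There are $|\K|^d=p^b$ choices for $(c_i)_{i\in I}$. There are at most $2^b$ choices for $I$, at most $2^{D+t(d+1)}$ for $\nu$, and at most $Nd+dD+bD+1\le p^2$ for $\sigma$. The product of the last three numbers is $2^{O(b)}\le p^b$. The total is at most $p^{3b}$.
\end{proof}

Let $\cT_u$ be the set of tuples $(w_1,\dots,w_s)\in(\K[T]_{<b})^s$ in which every $w_i$ with $i\ge t$ is pinned, in some position $a\in[t]$, by some $(t-1)$-tuple of earlier entries. Note that $\cT_u$ does not depend on any received word.

\begin{lemma}\label{lem:patterns}
We have $|\cT_u|=O(p^{(t-1)B+3bs})$. For every $\bm z$, any $s$ elements of $\cL(\bm z)$ can be ordered so that their views at $u$ form a tuple in $\cT_u$.
\end{lemma}

\begin{proof}
The first $t-1$ entries of a tuple in $\cT_u$ have $p^B$ possible values each. By Lemma~\ref{lem:pinned}, each later entry has at most $ts^{t-1}p^{3b}$.

We order the $s$ elements from last to first. As long as at least $t$ elements remain, choose any $t$ of them. They satisfy $Q[\bm f]=0$, so one of their views is pinned by the other $t-1$. Put that element in the last free position and remove it. The final $t-1$ elements fill the first positions.
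\end{proof}

\subsection{The Subcode}

The subcode is specified by two hash functions on views. Set
\[
J=\Big\lceil\frac{4k}B\Big\rceil,\qquad
\tau=1+\Big\lceil\log_2\frac2\eps\Big\rceil,\qquad
J'=\Big\lceil\frac{2\tau k}B\Big\rceil,\qquad
B'=\Big\lfloor\frac{\eps B}{20\tau}\Big\rfloor,\qquad
\ell=\Big\lceil\frac{105s\tau}\eps\Big\rceil .
\]
Both $J$ and $J'$ are less than $p$. Identify $\F_p^B$ with $\F_{p^B}$, and sample the following maps.
\begin{itemize}
\item A linear map $\varphi:\F_p^B\to\F_p^{4b}$, obtained by applying a random polynomial $\sum_{i<s}\eta_iX^{p^i}$ as in (H1) and keeping the first $4b$ coordinates.
\item A map $\psi:\F_p^B\to\F_p^{B'}$, obtained by applying a random polynomial of degree less than $\ell$ as in (H2) and keeping the first $B'$ coordinates.
\end{itemize}
The space
\[
U=\{f\in\cP_k:\ \varphi(v_u(f))=0\text{ for all }u\in[J]\}
\]
has dimension at least $k-4bJ$. By Gaussian elimination we find an injective linear map $\iota:\F_p^{k-4bJ}\to U$. Put $k'=k-4bJ-B'J'$. For a message $x\in\cP_{k'}\cong\F_p^{k'}$, let
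\[
\hat x=\big(x,\ \psi(v_1(x)),\dots,\psi(v_{J'}(x))\big)\in\F_p^{k-4bJ}.
\]
We encode $x$ as $\Enc(\iota(\hat x))$, and call the resulting code $\cC_{\varphi,\psi}$. The encoder is injective for every choice of $\varphi$ and $\psi$.

\begin{definition}[Good seeds]\label{def:good}
The map $\varphi$ is \emph{good} if, for every $u\in[J]$, no $\F_p$-linearly independent tuple in $\cT_u$ lies entirely in $\ker\varphi$. The map $\psi$ is \emph{good} if its graph meets every subspace of $\F_p^{B+B'}$ of dimension at most $2s$ in fewer than $\ell$ points.
\end{definition}

\begin{lemma}\label{lem:good}
Each of $\varphi$ and $\psi$ is good with probability at least $1-p^{-B/2}$.
\end{lemma}

\begin{proof}
By (H1), a linearly independent $s$-tuple lies in $\ker\varphi$ with probability $p^{-4bs}$. Since $bs=tB$, Lemma~\ref{lem:patterns} bounds the probability that $\varphi$ is not good by
\[
O\big(J\,p^{(t-1)B+3bs-4bs}\big)=O(Jp^{-B})\le p^{-B/2}.
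\]

An $\ell$-tuple in $\F_p^{B+B'}$ of rank at most $2s$ is specified by $2s$ spanning vectors and $2s\ell$ coefficients. So there are at most $p^{4sB+2s\ell}$ such tuples. If the entries of a tuple are distinct, then by (H2) they all lie on the graph of $\psi$ with probability at most $p^{-\ell B'}$. For large $n$ we have $B'\ge\eps B/(21\tau)$, and hence $\ell B'\ge5sB$. So $\psi$ fails to be good with probability at most $p^{-sB+2s\ell}\le p^{-B/2}$.
\end{proof}

\begin{lemma}\label{lem:dimension}
If $\varphi$ is good, then for every $\bm z$ the set $\cL(\bm z)\cap U$ spans a space of dimension less than $2s$.
\end{lemma}

\begin{proof}
Suppose that $2s$ linearly independent elements of $\cL(\bm z)\cap U$ span a space $V$, and let $u\in[J]$. If $\dim v_u(V)\ge s$, then $s$ of these elements have linearly independent views at $u$. These views lie in $\ker\varphi$, and by Lemma~\ref{lem:patterns} they can be ordered to form a tuple in $\cT_u$. This contradicts the goodness of $\varphi$.

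Hence $\dim(V\cap\ker v_u)>s$ for every $u\in[J]$. These dimensions sum to more than $sJ\ge4sk/B$, contradicting Lemma~\ref{lem:design} with $w=2s$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
The code $\cC_{\varphi,\psi}$ has rate at least $1-h-\eps$. It can be sampled in polynomial time from $O(n^{1-\eps/4}\log n)$ random bits, and it is encodable in polynomial time. With probability at least $1-2^{-n^{1-\eps/4}}$, both $\varphi$ and $\psi$ are good. In that case the code is $(\rho,L)$-list-decodable with
\[
L=\big\lceil\ell^{\tau/(\tau-1)}\big\rceil=O\big(\eps^{-3}\log(2/\eps)\big).
\]
\end{theorem}

\begin{proof}
We have $4bJ\le16k/\kappa+4b\le\eps N/4+o(N)$ and $B'J'\le\eps N/10+o(N)$. So $k'\ge(1-h-0.85\eps-o(1))N$, and the rate $(k'\log_qp)/n$ is at least $1-h-\eps$ for large $n$.

The seed consists of $s+\ell=O(1)$ elements of $\F_{p^B}$, that is, of $O(d\log n)$ bits. Sampling and encoding involve only field arithmetic and linear algebra. By Lemma~\ref{lem:good} and Section~\ref{sec:indep}, the seed fails to be good with probability at most $4p^{-B/2}\le2^{-d}$.

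Now suppose that both maps are good. Fix $\bm z$, and let $S$ be the set of messages $x$ with $\iota(\hat x)\in\cL(\bm z)$. By Lemma~\ref{lem:dimension}, the vectors $\hat x$ with $x\in S$ span a space of dimension less than $2s$. Both $x$ and the pair $(v_u(x),\psi(v_u(x)))$, for $u\in[J']$, are linear functions of $\hat x$. It follows that $V=\mathrm{span}(S)$ has dimension less than $2s$. It also follows, since $\psi$ is good, that $|v_u(S)|<\ell$ for every $u\in[J']$.

By Lemma~\ref{lem:design}, every subspace $V'\le V$ satisfies
\[
\sum_{u\in[J']}\dim v_u(V')\ge\Big(J'-\frac{2k}B\Big)\dim V'\ge J'\Big(1-\frac1\tau\Big)\dim V' .
\]
Lemma~\ref{lem:BL} now gives $|S|^{J'(1-1/\tau)}<\ell^{J'}$, so $|S|<\ell^{\tau/(\tau-1)}$. Finally, $s=O(\eps^{-2})$ and hence $\ell=O(\eps^{-3}\log(2/\eps))$. Since $\tau-1\ge\log_2(2/\eps)$, the factor $\ell^{1/(\tau-1)}$ is bounded by an absolute constant.
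\end{proof}

Goodness of a seed is a condition on objects of size $o(n)$, so it can be tested in subexponential time.

\begin{proposition}\label{prop:det}
A good pair $(\varphi,\psi)$ can be found deterministically in time $2^{O(d\log n)}$. The code $\cC_{\varphi,\psi}$ can be list-decoded from radius $\rho$ within the same time bound.
\end{proposition}

\begin{proof}
In the proof of Lemma~\ref{lem:interp}, the space $\bigcup_W\cQ_W$ has dimension $2^{O(d)}$. Any nonzero element of it that satisfies the constraints will do, since the vanishing argument does not involve $W$. The functions $\mu_i$ can be tabulated in polynomial time, and the inequalities in that proof tolerate an additive error of $1/10$ in computing $\ln(G\mu_i(y))$. So $Q$ and $Q_{\bm z}$ can be found by linear algebra in time $2^{O(d)}$.

Given $Q$, we can test \eqref{eq:pinned}, and hence list each $\cT_u$, in time $p^{O(B)}$. We then try all $p^{O(B)}$ seeds, and check Definition~\ref{def:good} by enumerating tuples.

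To decode $\bm z$, list the solutions of $Q_{\bm z}[f]=0$ by Proposition~\ref{prop:kop}. Keep those that lie in $\cL(\bm z)$ and have the form $\iota(\hat x)$.
\end{proof}

\section{Challenge of Moving to Linear Codes}\label{sec:linear}

In this section $q$ is a prime power, and $k$ is the dimension of a linear code in $\F_q^n$.

One might hope to obtain binary linear codes by running our construction over a field of characteristic $2$. Lemma~\ref{lem:interp} holds there, but the bound on the list size does not. Consider the field of size $q_0^2$ and the polynomials $\sum c_{ij}X^{i+jq_0}$, with $0\le i,j<\lfloor Rq_0\rfloor$ and $c_{ji}=c_{ij}^{q_0}$. They lie in the full-length Reed--Solomon code of rate $R$, and all of their values lie in $\F_{q_0}$. Thus input lists of size $q_0$ already capture a constant-rate subcode, although for $R<1/2$ this size is well below capacity. Such subfield examples go back to \cite{GR06}; see \cite{AGG26} for related limitations.

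For linear codes we therefore remain within the framework of \cite{MRSY24}, where we can determine the exact cost. Call a random $k$-dimensional code $\cC\le\F_q^n$ \emph{$\ell$-uniform} if, for each $j\le\ell$, any $j$ linearly independent vectors all lie in $\cC$ with probability at most $q^{-j(n-k)}$. This is the condition that \cite{MRSY24} uses to establish $\ell$-local similarity, and through it the Elias bound and the other local properties of random linear codes. Our ensemble is a variant of their generalized Wozencraft ensemble. The added ingredient is that the adjoint of a linearized polynomial is again linearized.

\begin{proposition}\label{prop:linear}
Let $1\le\ell\le\min\{k,n-k\}$ and $m=\max\{k,n-k\}$. From $\ell m$ uniform elements of $\F_q$, one can sample in polynomial time a $k$-dimensional code $\cC\le\F_q^n$ such that both $\cC$ and $\cC^\perp$ are $\ell$-uniform. Every ensemble with this property requires at least $\ell m\log_2q$ random bits.
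\end{proposition}

\begin{proof}
Regard $\F_q^k$ and $\F_q^{n-k}$ as subspaces of $\F_{q^m}$, and let $\Tr$ be the trace to $\F_q$. Sample $f(X)=\sum_{i<\ell}f_iX^{q^i}$ uniformly, and define $A\in\F_q^{k\times(n-k)}$ by $xAy^\top=\Tr(f(x)y)$. Let $\cC=\{(x,xA)\}$, so that $\cC^\perp=\{(-yA^\top,y)\}$.

By (H1) and the nondegeneracy of the trace form, the map $x\mapsto xA$ sends any $j\le\ell$ linearly independent vectors to independent uniform ones. Moreover,
\[
\Tr(f(x)y)=\Tr\big(x^{q^{\ell-1}}f^*(y)\big),\qquad\text{where}\quad f^*(Y)=\sum_{i<\ell}(f_iY)^{q^{\ell-1-i}} .
\]
The polynomial $f^*$ has the same distribution as $f$. So the map $y\mapsto yA^\top$ has the same property.

Linearly independent vectors $(x_1,x_1'),\dots,(x_j,x_j')$ can all lie in $\cC$ only if $x_1,\dots,x_j$ are linearly independent. In that case they do so with probability $q^{-j(n-k)}$. Symmetrically, the probability for $\cC^\perp$ is at most $q^{-jk}$.

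For the lower bound, fix any code in the support of the ensemble. It contains $\ell$ linearly independent vectors, so it is sampled with probability at most $q^{-\ell(n-k)}$. Applying the same argument to its dual bounds this probability by $q^{-\ell k}$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:linear} also repairs a step in the arXiv version of \cite{MRSY24}. Lemma 4.1 there uses that a full-rank matrix times a tall Vandermonde matrix has full rank, which can fail. For example, when $\ell=1$ their row-column generator matrix has rank at most $2$.
\end{remark}

Two questions remain. The first is whether the Elias bound can be reached with $o(n)$ random bits. Our list size contains one factor of about $1/\eps$ from $t$ and one from each hash function, and we do not know how to remove the latter two. The second is whether Theorem~\ref{thm:intro-explicit} has an analogue for binary linear codes. Such a code would have only $2^{o(n)}$ words of weight at most $\rho n$, and $o(n)$ pseudorandom parity checks would remove all the nonzero ones. This would give codes approaching the GV bound from sublinear randomness.

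\begin{thebibliography}{BCPZZ26}
\small

\bibitem[AGG26]{AGG26} O.~Alrabiah, R.~Goyal, and V.~Guruswami. Combinatorial limitations of list-decoding Reed--Solomon codes. arXiv:2611.07607, 2026.

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem[BCC$^+$26]{BCC26} J.~Brakensiek, Y.~Chen, M.~Cheraghchi, R.~Goyal, V.~Guruswami, A.~Putterman, and Z.~Zhang. Explicit subspace evasive sets via subspace designs. arXiv:2611.14909, 2026.

\bibitem[BCDZ25]{BCDZ25} J.~Brakensiek, Y.~Chen, M.~Dhar, and Z.~Zhang. Combinatorial bounds for list recovery via discrete Brascamp--Lieb inequalities. arXiv:2510.13775, 2025.

\bibitem[BCPZZ26]{BCPZZ26} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005, 2026.

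\bibitem[CDK$^+$13]{CDKSY13} M.~Christ, J.~Demmel, N.~Knight, T.~Scanlon, and K.~Yelick. Communication lower bounds and optimal algorithms for programs that reference arrays, Part 1. arXiv:1308.0068, 2013.

\bibitem[Eli91]{Eli91} P.~Elias. Error-correcting codes for list decoding. \emph{IEEE Trans. Inform. Theory}, 37(1), 1991.

\bibitem[Ful98]{Ful98} W.~Fulton. \emph{Intersection Theory}. Springer, second edition, 1998.

\bibitem[GGH26]{GGH26} R.~Goyal, V.~Guruswami, and J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.

\bibitem[GHK11]{GHK11} V.~Guruswami, J.~H{\aa}stad, and S.~Kopparty. On the list-decodability of random linear codes. \emph{IEEE Trans. Inform. Theory}, 57(2), 2011.

\bibitem[GK16]{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36(2), 2016.

\bibitem[GM22]{GM22} V.~Guruswami and J.~Mosheiff. Punctured low-bias codes behave like random linear codes. In \emph{FOCS}, 2022.

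\bibitem[GN14]{GN14} Y.~Geng and C.~Nair. The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages. \emph{IEEE Trans. Inform. Theory}, 60(4), 2014.

\bibitem[GR06]{GR06} V.~Guruswami and A.~Rudra. Limits to list decoding Reed--Solomon codes. \emph{IEEE Trans. Inform. Theory}, 52(8), 2006.

\bibitem[GR08]{GR08} V.~Guruswami and A.~Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inform. Theory}, 54(1), 2008.

\bibitem[GR09]{GR09} V.~Guruswami and A.~Rudra. Better binary list decodable codes via multilevel concatenation. \emph{IEEE Trans. Inform. Theory}, 55(1), 2009.

\bibitem[HKS26]{HKS26} P.~Harsha, M.~Kumar, and R.~Saptharishi. Reed--Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610, 2026.

\bibitem[Jer26]{Jer26} F.~G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870, 2026.

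\bibitem[JS25]{JS25} F.~G. Jeronimo and N.~Shagrithaya. Probabilistic guarantees to explicit constructions: local properties of linear codes. arXiv:2510.06185, 2025.

\bibitem[Kop15]{Kop15} S.~Kopparty. List-decoding multiplicity codes. \emph{Theory of Computing}, 11, 2015.

\bibitem[KR26]{KR26} M.~Kumar and N.~Ron-Zewi. Advances in list decoding of polynomial codes. arXiv:2603.03841, 2026.

\bibitem[KV03]{KV03} R.~Koetter and A.~Vardy. Algebraic soft-decision decoding of Reed--Solomon codes. \emph{IEEE Trans. Inform. Theory}, 49(11), 2003.

\bibitem[LW18]{LW18} R.~Li and M.~Wootters. Improved list-decodability of random linear binary codes. In \emph{APPROX/RANDOM}, 2018.

\bibitem[MRR$^+$20]{MRRSW20} J.~Mosheiff, N.~Resch, N.~Ron-Zewi, S.~Silas, and M.~Wootters. LDPC codes achieve list decoding capacity. In \emph{FOCS}, 2020.

\bibitem[MRSY24]{MRSY24} J.~Mosheiff, N.~Resch, K.~Shang, and C.~Yuan. Randomness-efficient constructions of capacity-achieving list-decodable codes. arXiv:2402.11533, 2024.

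\bibitem[NN93]{NN93} J.~Naor and M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 22(4), 1993.

\bibitem[Oes82]{Oes82} J.~Oesterl\'e. R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\mathbb Z_p^N$. \emph{Invent. Math.}, 66, 1982.

\bibitem[PP23]{PP23} A.~Putterman and E.~Pyne. Pseudorandom linear codes are list decodable to capacity. arXiv preprint, 2023.

\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54, 1990.

\bibitem[TS17]{TS17} A.~Ta-Shma. Explicit, almost optimal, epsilon-balanced codes. In \emph{STOC}, 2017.

\end{thebibliography}

\end{document}
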